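\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{thm}[Def]{Theorem}
\newtheorem{lem}[Def]{Lemma}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\WF}{WF}

\title[Periodic distributions with narrow spectrum]{Periodic distributions with narrow spectrum and algebraic sets}
\author{Claude}
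\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study periodic distributions on $\R^n$ whose support has locally finite $c$-dimensional Hausdorff measure. Alon and Kummer showed that a periodic $C^{1+\eps}$ hypersurface is the torus zero set of an essentially Lee--Yang polynomial if its directed measure, in a suitable irrational direction, has Fourier support in a proper double cone.

We find the optimal cone condition for algebraicity, in every codimension and with no assumption of smoothness, positivity or transversality. The support of a real distribution is semialgebraic as soon as its Fourier coefficients decay superexponentially outside a closed cone containing no subspace of dimension $n-c+1$. For double cones we obtain the Lee--Yang conclusion in the same generality. Under the optimal condition, that conclusion holds for hypersurfaces exactly when $n=2$.
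\end{abstract}
\maketitle

\section{Introduction}

A periodic measure that lives on a thin set needs many frequencies. The model case is the Haar measure of a $c$-dimensional subtorus of $(\R/\Z)^n$, whose frequencies fill a lattice of rank $d=n-c$. With one more dimension of frequencies there is no rigidity at all. Indeed, the product of an arbitrary closed curve in $(\R/\Z)^{d+1}$ with a torus of dimension $c-1$ carries a measure whose frequencies lie in a subspace of dimension $d+1$. We show that, for real measures, such a subspace is the only obstruction to rigidity.

Our starting point is Meyer's notion \cite{Meyer} of a \emph{lighthouse}. In the periodic setting this is a positive measure, supported on a closed null set, whose Fourier support lies in $C\cup-C$ for a proper cone $C$. Torus zero sets of Lee--Yang polynomials carry lighthouses \cite{KS,Meyer,AKKV}, and Alon and Kummer \cite{AK} proved the following converse. Let $\Sigma$ be a periodic immersed $C^{1+\eps}$-hypersurface with unit normal $\mathbf n$, and let $\ell$ be positive on $C$ with $\Q$-linearly independent entries. If the directed measure $m_\ell=|\langle\mathbf n,\ell\rangle|\,d\sigma$ is a lighthouse with cone $C$, then $\Sigma$ is the torus zero set of an essentially Lee--Yang polynomial.

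We replace the double cone by the following notion.

\begin{Def}[Spectral cone, narrow cone]
The \emph{spectral cone} $W(u)$ of a periodic distribution $u$ consists of $0$ and of all $\xi\neq0$ that have no conic neighborhood in which $\widehat u$ decays superexponentially, that is, in which $\widehat u(k)=O(e^{-A|k|})$ for every $A$.

A closed cone is \emph{$d$-narrow} if it contains no half-space $L+\R_{\ge0}\,\omega$, where $L$ is a $d$-dimensional subspace and $\omega\notin L$.
\end{Def}

Any closed cone containing $\supp\widehat u$ contains $W(u)$. If $u$ is real, then $W(u)=-W(u)$, so $W(u)$ is $d$-narrow exactly when it contains no subspace of dimension $d+1$. A closed cone that meets some $c$-dimensional subspace only at $0$ is $d$-narrow; in particular, proper double cones are $1$-narrow. In general, however, a $d$-narrow cone can meet every $c$-dimensional subspace nontrivially.

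Our first result says that a narrow spectrum forces the support to be at least $c$-dimensional at every point and every scale.

\begin{thm}[Size of support]\label{thm:size}
Let $1\le d\le n-1$ and $c=n-d$. If $W(u)$ is $d$-narrow, then there is $\eta>0$ such that
\[
\cH^c(\supp u\cap B(x,r))\ge\eta r^c\qquad\text{for all }x\in\supp u,\ 0<r\le1.
\]
\end{thm}

Theorem \ref{thm:main} describes the supports that are no larger than this.

\medskip
\textbf{Our main result is that if $W(u)$ is $d$-narrow and $\supp u$ has locally finite $\cH^{n-d}$-measure, then $\supp u$ is a semialgebraic subset of the torus, of pure dimension $n-d$.}
\medskip

Theorem \ref{thm:LY} deduces that any lighthouse whose support has locally finite $\cH^{n-1}$-measure is supported exactly on the torus zero set of an essentially Lee--Yang polynomial. So the theorem of \cite{AK} needs neither smoothness, nor the particular density, nor the direction $\ell$. Theorem \ref{thm:sharp} shows that our hypotheses are sharp.

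The proof in \cite{AK} intersects $\Sigma$ with an irrational line and uses the classification of one-dimensional Fourier quasicrystals \cite{KS,OU,ACV}. Two recent papers on Fourier quasicrystals treat higher codimension. Alon and Kummer \cite{AK2} introduce lighthouse manifolds, whose Fourier support avoids an open cone around a $c$-dimensional subspace, and prove that they are torus parts of varieties of Lee--Yang type. Wei \cite[Theorem F]{Wei} considers a real-analytic $c$-manifold transverse to a $d$-dimensional subspace, with a continuous positive density. He proves algebraicity when the projection of the Fourier support to that subspace is proper. Properness is not a cone condition, so his theorem is not a special case of ours. In all three results the spectrum moves away from one fixed $c$-dimensional subspace. Here there need be no such subspace, and Theorem \ref{thm:sharp}(4) gives a hypersurface with narrow spectrum to which every direction is tangent somewhere. For dimension bounds for measures whose spectrum avoids a fixed subspace, see \cite{RW,AW}.

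Our main tool is Kashiwara's watermelon theorem \cite[Theorem 9.6.6]{Hor}. We need a quantitative form, which we obtain by following the proof via the FBI transform \cite{Sj,DKSU}. The finite-rank moment matrices of Section \ref{sec:moments} go back to Kronecker, and counting with the Schwarz lemma goes back to Siegel \cite{Siegel}. Fiber moments also appear in \cite{Wei}, and both \cite{AK2} and \cite{Wei} reach algebraicity by bounding dimensions of spaces of trigonometric polynomials.

\section{Preliminaries and results}

\subsection{Preliminaries}
Throughout, $1\le d\le n-1$ and $c=n-d$, and periodic means $\Z^n$-periodic. Distributions and measures may be complex. We write $B(x,r)$ for an open ball, $\Sph$ for the unit sphere, and $E_\eps$ for the closed $\eps$-neighborhood of $E$. A periodic set $S$ has \emph{finite $c$-volume} if $\cH^c(S\cap[0,1)^n)<\infty$. The terms \emph{semialgebraic} and \emph{Zariski closure} refer to the image of $S$ in $\T^n\subset(\C^*)^n$ under $x\mapsto\exp(2\pi ix)$.

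The same map identifies Laurent polynomials with the algebra $\cP$ of trigonometric polynomials. For an integer $N\ge1$, let $\cP_N$ be the span of the characters with frequencies $|k|\le N$. Put $\|q\|_E=\sup_E|q|$.

The cone $W(u)$ is closed, and it equals $\{0\}$ exactly when $u$ is an entire function. It does not grow when $u$ is multiplied by a trigonometric polynomial or convolved with an integrable function.

A \emph{proper cone} is a closed convex cone $C$ that has interior points and contains no line. Its dual is $C^*$. For a Laurent polynomial $p$ put
\[
\Sigma(p)=\{x\in\R^n\mid p(\exp(2\pi ix))=0\}.
\]
Following \cite{AK}, we call $p$ \emph{essentially Lee--Yang} with respect to a nonempty open cone $K$ if $p(\exp(2\pi iz))\ne0$ whenever $\operatorname{Im}z\in K\cup-K$.

\subsection{Main results}

\begin{thm}[Narrow implies algebraic]\label{thm:main}
Let $u\neq0$ be a periodic distribution whose support $S$ has finite $c$-volume. If $W(u)$ is $d$-narrow, then $S$ is semialgebraic of pure dimension $c$, and its Zariski closure has complex dimension $c$.
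\end{thm}

For hypersurfaces we can say more, even if the lighthouse has several beams.

\begin{thm}[Lighthouse implies Lee--Yang]\label{thm:LY}
Let $u\ne0$ be a periodic distribution whose support $S$ has finite $(n-1)$-volume.
\begin{enumerate}
\item If each connected component of $W(u)\cap\Sph$ lies in an open hemisphere, then $S=\Sigma(p_1)\cup\dots\cup\Sigma(p_m)$ with all $p_i$ essentially Lee--Yang.
\item If $W(u)\subset C\cup-C$ for a proper cone $C$, then $S=\Sigma(p)$ with $p$ essentially Lee--Yang with respect to $\mathrm{int}(C^*)$.
\item If $\supp\widehat u\subset C\cup-C$, then moreover $\sum_{k\in C\cap\Z^n}\widehat u(k)z^k$ is a rational function.
\end{enumerate}
\end{thm}

\begin{thm}[Sharpness]\label{thm:sharp}
There are positive periodic measures $\mu$ with each of the following properties.
\begin{enumerate}
\item The Fourier support of $\mu$ lies in any prescribed rational subspace of dimension $d+1$, and $\supp\mu$ is a real-analytic $c$-manifold whose Zariski closure has dimension $c+1$.
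\item For any prescribed $A$ and proper cone $C$, we have $|\widehat\mu(k)|\le e^{-A|k|}$ outside $C\cup-C$, and $\supp\mu$ is a Zariski dense real-analytic hypersurface.
\item The measure $\mu$ is a lighthouse, and $\supp\mu$ is Zariski dense and has $\sigma$-finite $\cH^{n-1}$-measure.
\item For any prescribed $n\ge3$, the cone $W(\mu)$ is $1$-narrow, and $\supp\mu$ is an immersed real-analytic hypersurface that lies in no finite union of sets $\Sigma(p)$ with $p$ essentially Lee--Yang.
\end{enumerate}
\end{thm}

Rational subspaces are dense in the Grassmannian. Hence Theorems \ref{thm:main} and \ref{thm:sharp}(1) give an exact criterion for symmetric open cones $O\subset\R^n\setminus\{0\}$. The condition $W(u)\subset O\cup\{0\}$ forces supports of finite $c$-volume to be semialgebraic \emph{if and only if} $O\cup\{0\}$ contains no subspace of dimension $d+1$.

For $n=2$, every $1$-narrow cone satisfies the hypothesis of Theorem \ref{thm:LY}(1). By Theorem \ref{thm:sharp}(4), this is the only dimension in which narrowness alone gives the Lee--Yang conclusion.

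\subsection{Tame sets and breakdown of Theorem \ref{thm:main}}
Let $S=\supp u$. We aim to show that the restriction of $\cP_N$ to $S$ has dimension $O(N^c)$. The following is a local version of this property.

\begin{Def}[Tame set]
A bounded set $E\subset\R^n$ is \emph{tame} if for every $A\ge1$ there is a constant $C_A$ such that each $\cP_N$ has a subspace of codimension at most $C_AN^c$ on which
\[
\|q\|_{S\cap E}\le e^{-AN}\|q\|_S .
\]
We denote by $T$ the set of points that have no tame neighborhood.
\end{Def}

Finite unions of tame sets are tame. Thus $T$ is a closed subset of $S$, and every compact set disjoint from $T$ is tame. Theorem \ref{thm:main} will follow from the next two theorems.

\begin{thm}\label{thm:remove}
If $W(u)$ is $d$-narrow and $\cH^c(T)=0$, then $T=\emptyset$.
\end{thm}

\begin{thm}\label{thm:null}
If $W(u)$ is $d$-narrow and $S$ has finite $c$-volume, then $\cH^c(T)=0$.
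\end{thm}

\subsection{Summary and structure of the paper}
A ball on which $u$ vanishes spreads microlocal regularity along its normal direction. After $d$ balls with independent normals, $u$ is analytic in the $c$ remaining directions. After $d+1$ balls, it vanishes. Applied to $|q|^{2j}u$ with $j\to\infty$, the same estimate propagates smallness of a trigonometric polynomial $q$ along $S$.

Section \ref{sec:chains} makes this precise and proves Theorems \ref{thm:size} and \ref{thm:remove}. Section \ref{sec:moments} proves Theorem \ref{thm:null}. Sections \ref{sec:main}, \ref{sec:LY} and \ref{sec:sharp} prove the three main results. The appendix contains the Gaussian estimates.

\section{Proof of Theorems \ref{thm:size} and \ref{thm:remove}, and the relation between empty balls and the spectrum}\label{sec:chains}

In Sections \ref{sec:chains}--\ref{sec:main} we fix $u$ with $W(u)$ $d$-narrow and put $S=\supp u$. The half-spaces of dimension $d+1$ form a compact family. So we can fix $\eps_*>0$ such that the closed cone
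\[
\Gamma=\{\xi\mid\dist(\xi,W(u))\le\eps_*|\xi|\}
\]
is still $d$-narrow. If $W(v)\subset W(u)$, then $\widehat v$ decays superexponentially on $\Z^n\setminus\Gamma$.

\subsection{The FBI transform}
For a measure $\nu$ and parameters $\lambda\ge1$ and $0<\rho\le1$, put
\[
\Phi_\rho(x,\xi)=\int_{\R^n}\exp\Big(-\frac{\lambda|y-x|^2}{2\rho}-i\lambda\langle\xi,y-x\rangle\Big)\,d\nu(y).
\]
We call a periodic measure $\nu$ \emph{$(\lambda,M)$-admissible} if $|\nu|([0,1)^n)\le M$ and
\[
|\widehat\nu(k)|\le Me^{-\lambda}\quad\text{whenever }\dist(2\pi k,\Gamma)\ge\lambda .
\]
The next lemma is proved in the appendix. Part (3) is the quantitative watermelon theorem.

\begin{lem}[Gaussian estimates]\label{lem:gauss}
There is $C_0=C_0(n)$ such that every $(\lambda,1)$-admissible $\nu$ satisfies the following.
\begin{enumerate}
\item If $\dist(\xi,\Gamma)\ge2$, then $|\Phi_1(x,\xi)|\le C_0e^{-\lambda/4}$.
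\item If $\rho'\le\rho$, then $|\Phi_{\rho'}(x,\xi)|\le\sup_{|\zeta|\le1}|\Phi_\rho(x,\xi+\zeta)|+C_0e^{-\rho'\lambda/4}$.
\item Let $0<\delta\le\frac1{16}$, $R\ge1$, $A\geq 1$, and put $\delta'=\frac\delta2e^{-2\pi R/\sqrt\delta}$. Let $\omega$ be a unit vector. Suppose that $|\nu|(B(x_0+\rho\omega,\rho))\le e^{-\lambda}$, and that $|\Phi_\rho(x,\xi)|\le Ae^{-\delta\rho\lambda}$ for all $x\in B(x_0,\rho)$. Then
\[
|\Phi_\rho(x,\xi+t\omega)|\le C_0Ae^{-\delta'\rho\lambda}\quad\text{for }x\in B(x_0,\delta'\rho),\ |t|\le R.
\]
\end{enumerate}
\end{lem}

Admissible measures will come from powers of trigonometric polynomials.

\begin{lem}\label{lem:powers}
Let $\mu$ be a periodic measure with $W(\mu)\subset W(u)$. Let $\varphi\in\cP$, and let $q\in\cP_N$ satisfy $|q|\le1$ on $\supp\mu$. Then there is $M$ such that $q^j\varphi\mu$ is $(\lambda,M)$-admissible for all $j\ge0$ and all $\lambda\ge\max(1,4\pi jN)$.
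\end{lem}
\begin{proof}
The bound on the total variation is clear. Let $\dist(2\pi k,\Gamma)\ge\lambda$. Every frequency $k'$ of $q^j$ has $|2\pi k'|\le\lambda/2$, so $k-k'\notin\Gamma$ and $|k-k'|\ge\lambda/4\pi$. Hence $\widehat{\varphi\mu}(k-k')=O(e^{-A\lambda})$ for every $A$. If $b\ge1$ bounds the $\ell^1$-norm of $\widehat q$, then the $\ell^1$-norm of $\widehat{q^j}$ is at most $b^j\le b^\lambda$. Take $A=1+\log b$.
\end{proof}

\subsection{Chains of balls}
A \emph{frame} is a sequence of unit vectors $\omega_1,\dots,\omega_m$, each at distance at least $\frac12$ from the span of the previous ones. For a frame of length $d+1$, the affine space $\omega_{d+1}+\spn(\omega_1,\dots,\omega_d)$ is not contained in $\Gamma$, since $\Gamma$ is a $d$-narrow closed cone. Frames form a compact set. Hence there are $R\ge R_0\ge1$ such that every frame of length $d+1$ satisfies
\begin{equation}\label{eq:frame}
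\dist\Big(R_0\,\omega_{d+1}+\sum_{i=1}^dt_i\omega_i,\ \Gamma\Big)\ge d+3\quad\text{for some }t\in[-R,R]^d.
\end{equation}
With this $R$, put $\delta_0=\frac1{16}$, $\delta_i=\delta_{i-1}'$ as in Lemma \ref{lem:gauss}(3), and $\kappa=\delta_{d+1}$.

\begin{Def}[Chain]
A \emph{chain} of length $m\le d+1$ is a sequence of closed balls $B_i=\overline B(x_i+\rho_i\omega_i,\rho_i)$, $1\le i\le m$, such that $\omega_1,\dots,\omega_m$ is a frame, $\rho_1\le1$, and
\[
\overline B(x_{i+1},\rho_{i+1})\subset B(x_i,\kappa\rho_i)\quad\text{for }i<m .
\]
Its \emph{scale} is $\rho=\rho_m$, its \emph{target} is $U=B(x_m,\kappa\rho)$, and its \emph{span} is $L=\spn(\omega_1,\dots,\omega_m)$. It \emph{avoids} a set $E$ if all $B_i$ are disjoint from $E$.
\end{Def}

\begin{rem}\label{rem:shrink}
Suppose that only the interiors of the $B_i$ are disjoint from $E$. Replace $(x_i,\rho_i)$ by $(x_i+\eps\omega_i,\rho_i-\eps)$ with $\eps$ small. The new chain avoids $E$, and its target contains the original point $x_m$.
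\end{rem}

\begin{prop}\label{prop:chain}
Consider a chain of length $m$, and a $(\lambda,M)$-admissible measure $\nu$ with $|\nu|(B_i)\le Me^{-\lambda}$ for all $i$. Then
\[
|\Phi_\rho(x,\xi)|\le C_1Me^{-\kappa\rho\lambda}\quad\text{for all }x\in U,
\]
with $C_1=C_1(n)$, in each of the following cases:
\begin{enumerate}
\item[(a)] $m=d+1$ and $\xi=0$;
\item[(b)] $m=d$ and $\xi$ is within distance $1$ of the sphere of radius $R_0$ in $L^\perp$.
\end{enumerate}
\end{prop}
\begin{proof}
We may take $M=1$. Let $X_i$ be the set of $\xi$ such that
\[
\dist(\xi+t_1\omega_1+\dots+t_i\omega_i,\Gamma)\ge i+2\quad\text{for some }t\in[-R,R]^i .
\]
We show by induction that $\Phi_{\rho_i}=O(e^{-\delta_i\rho_i\lambda})$ on $B(x_i,\kappa\rho_i)\times X_i$. For $i=0$ we take $\rho_0=1$ and replace the ball by $\R^n$. The claim is then Lemma \ref{lem:gauss}(1).

Let $i\geq1$ and $\xi\in X_i$, and put $\xi'=\xi+t_i\omega_i$. Then $\overline B(\xi',1)\subset X_{i-1}$. By the induction hypothesis and Lemma \ref{lem:gauss}(2), we have $\Phi_{\rho_i}(x,\xi')=O(e^{-\delta_{i-1}\rho_i\lambda})$ for $x\in B(x_i,\rho_i)$. Lemma \ref{lem:gauss}(3) completes the step. In both cases (a) and (b), \eqref{eq:frame} shows that $\xi\in X_m$.
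\end{proof}

\begin{prop}[Propagation of smallness]\label{prop:small}
Consider a chain of length $d+1$. Let $q\in\cP_N$ and $\lambda\ge8\pi N$. If $\|q\|_S\le1$ and $|q|^2\le e^{-\lambda}$ on each $S\cap B_i$, then $|q|^2\le e^{-\kappa\rho\lambda/2}$ on $S\cap U$.
\end{prop}
\begin{proof}
We first prove the statement with $S$ replaced by the support of a periodic measure $\mu$ with $W(\mu)\subset W(u)$. Let $x$ be the center of $U$, and put
\[
h(y)=|q(y)|^2e^{-\lambda|y-x|^2/2\rho},\qquad\theta=e^{-\kappa\rho\lambda}.
\]
Fix $\varphi\in\cP$. By Lemma \ref{lem:powers} applied to $|q|^2\in\cP_{2N}$, there is $M$ such that, for all $j\geq1$, the measure $|q|^{2j}\varphi\mu$ is $(j\lambda,M)$-admissible and has variation at most $Me^{-j\lambda}$ on each $B_i$. Proposition \ref{prop:chain}(a) gives
\[
\int_{\R^n}h^j\varphi\,d\mu=O(\theta^j).
\]
Let $\sigma$ be the image of the finite measure $h\varphi\mu$ under $h$. It is a measure on $[0,1]$ whose moments are $O(\theta^j)$. So its Cauchy transform extends holomorphically to $|z|>\theta$, and by Stieltjes inversion $\sigma$ vanishes on $(\theta,1]$. Integrating $(1-\theta/s)_+$ against $d\sigma(s)$ gives $\int(h-\theta)_+\varphi\,d\mu=0$.

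This holds for every $\varphi\in\cP$. Hence the continuous periodic function $\sum_{k\in\Z^n}(h-\theta)_+(\cdot+k)$ vanishes on $\supp\mu$, that is, $h\le\theta$ there. On $\supp\mu\cap U$ we get $|q|^2\le\theta e^{\kappa^2\rho\lambda/2}\le e^{-\kappa\rho\lambda/2}$.

Now let $\mu=u*\chi_\eps$, where $\chi_\eps$ is an approximate identity supported in $B(0,\eps)$, and let $0<\beta<1$. By compactness, $\beta q$ satisfies the hypotheses on $S_\eps\supset\supp\mu$ when $\eps$ is small. Every point of $S$ is a limit of points of $\supp(u*\chi_\eps)$. Let $\eps\to0$ and then $\beta\to1$.
\end{proof}

\subsection{Small sets admit chains}

\begin{lem}\label{lem:ball}
Let $E\subset\R^n$ be closed, $x\in E$ and $r>0$. Let $L$ be a subspace and $\pi$ the orthogonal projection to $L^\perp$. Suppose that $y\in L^\perp\setminus\pi(E\cap B(x,r))$ and $|y-\pi x|<r/100$. Then there are $x'\in E$, $0<\rho\le r/2$ and a unit vector $\omega$ with $\dist(\omega,L)\ge\frac12$ such that
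\[
\overline B(x',\rho)\subset B(x,r),\qquad B(x'+\rho\omega,\rho)\cap E=\emptyset,\qquad\pi(B(x',\rho))\subset B(y,2\rho).
\]
\end{lem}
\begin{proof}
Assume $x=0$ and $r=1$. Let $x'$ minimize $G(v)=|\pi v-y|+|v-\pi v|^2$ over $v\in E$. Then $G(x')\le G(0)<\frac1{100}$, so $|x'|<\frac18$. Hence $a=|\pi x'-y|$ lies in $(0,\frac1{100})$. The gradient
\[
g=\nabla G(x')=(\pi x'-y)/a+2(x'-\pi x')
\]
satisfies $1\le|g|\le2$ and $\dist(g,L)=1$. The inequality $|w|\le(|w|^2+a^2)/2a$ gives
\[
G(x'+v)\le G(x')+\langle g,v\rangle+|v|^2/2a\quad\text{for all }v.
\]
So $G<G(x')$ on $B(x'-ag,a|g|)$, and this ball misses $E$. Take $\omega=-g/|g|$ and $\rho=a|g|$.
\end{proof}

\begin{lem}\label{lem:exist}
There is $\eta>0$ with the following property. Let $k\in\{c,c+1\}$, let $E$ be closed, $x\in E$ and $r\le1$. If $\cH^k(E\cap B(x,r))\le\eta r^k$, then some chain of length $n-k+1$ avoids $E$ and has a target that meets $E$ and lies in $B(x,r)$.
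\end{lem}
\begin{proof}
Let $\dim L\le n-k$. We claim that if $\eta$ is small in terms of $n$, then $y$ in Lemma \ref{lem:ball} can be chosen so that
\begin{equation}\label{eq:ratio}
\cH^k(E\cap B(x',\rho))\le C_2\eta\rho^k,\qquad C_2=C_2(n).
\end{equation}
Scale to $r=1$, and let $\sigma$ be the image under $\pi$ of $\cH^k$ restricted to $E\cap B(x,1)$. Since $\dim L^\perp\ge k$, the set $\pi(E\cap B(x,1))$ has Lebesgue measure $O(\eta)$ in $L^\perp$. Next consider the set of $y$ such that $\sigma(B(y,s))>A\eta s^k$ for some $s\le1$. By the Vitali lemma it is covered by balls of radii $5s_i$ with $s_i\le 1$ and $\sum s_i^k\le1/A$. So it has Lebesgue measure $O(1/A)$. For $A$ large and $\eta$ small, some $y$ with $|y-\pi x|<\frac1{100}$ lies in neither set. Then
\[
\cH^k(E\cap B(x',\rho))\le\sigma(B(y,2\rho))\le A\eta(2\rho)^k,
\]
which proves the claim.

Apply the claim first to $B(x,r)$ and $L=0$, and then successively to $B(x_i,\kappa\rho_i)$ and $L=\spn(\omega_1,\dots,\omega_i)$. By \eqref{eq:ratio}, each step multiplies $\eta$ by at most $C_2\kappa^{-k}$. So $n-k+1$ steps are possible if $\eta$ is small. Remark \ref{rem:shrink} finishes the proof.
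\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size}]
If the bound fails for the $\eta$ of Lemma \ref{lem:exist}, then some chain of length $d+1$ avoids $S$ and has a target meeting $S$. This contradicts Proposition \ref{prop:small} with $q=1$.
\end{proof}

\begin{lem}\label{lem:tamechain}
If a chain of length $d+1$ avoids $T$, then its target is disjoint from $T$.
\end{lem}
\begin{proof}
The union of the balls $B_i$ is tame. Given $A$, put $\lambda=A'N$ with $A'=\max(8\pi,4A/\kappa\rho)$. On a subspace of $\cP_N$ of codimension $O(N^c)$ we have $\|q\|^2_{S\cap B_i}\le e^{-\lambda}\|q\|_S^2$ for all $i$. On this subspace Proposition \ref{prop:small} gives $\|q\|_{S\cap U}\le e^{-AN}\|q\|_S$. So $U$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:remove}]
If $T\ne\emptyset$, then Lemma \ref{lem:exist} with $E=T$ and $k=c$ gives a chain that contradicts Lemma \ref{lem:tamechain}.
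\end{proof}

\section{Fiber moments and a proof of Theorem \ref{thm:null}}\label{sec:moments}

In this section and the next, $S$ has finite $c$-volume. Let $\Omega$ be the union of the targets of all chains of length $d$ that avoid $S$. We show that the open set $\Omega$ contains almost every point of $S$ and no point of $T$.

\begin{prop}\label{prop:ae}
We have $\cH^c(S\setminus\Omega)=0$.
\end{prop}
\begin{proof}
By the density theorem \cite[Theorem 6.2]{Mattila}, $\cH^c$-almost every $x\in S\setminus\Omega$ satisfies
\begin{equation}\label{eq:density}
\cH^c(S\cap B(x,r))=O(r^c),\qquad\cH^c(S\cap\Omega\cap B(x,r))=o(r^c)
\end{equation}
as $r\to0$. We show that no $x\in S$ satisfies \eqref{eq:density}.

Suppose that $x$ does. Choose $r_j\to0$ such that the sets $S^j=(S-x)/r_j$ converge, in the sense of Kuratowski, to a closed set $E\ni0$. By Theorem \ref{thm:size} and the first bound in \eqref{eq:density}, an $\eps$-separated subset of $S^j\cap B(0,2)$ has $O(\eps^{-c})$ points, uniformly in $\eps\le1$ and large $j$. The same then holds for $E\cap B(0,1)$. In particular $\cH^{c+1}(E\cap B(0,1))=0$.

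Lemma \ref{lem:exist} with $k=c+1$ gives a chain of length $d$ that avoids $E$ and whose target $U\subset B(0,1)$ meets $E$. For large $j$ this chain avoids $S^j$, and $U$ contains a ball of a fixed radius $s>0$ centered on $S^j$. Scaling back, $x+r_jU\subset\Omega$. Theorem \ref{thm:size} now gives $\cH^c(S\cap\Omega\cap B(x,r_j))\ge\eta(sr_j)^c$, contradicting \eqref{eq:density}.
\end{proof}

We will use the Bros--Iagolnitzer description of the analytic wave front set; see \cite{Sj} or \cite[Section 2.6]{HS}. Fix $\rho$ and $\xi_0\ne0$. If $\Phi_\rho=O(e^{-\delta\lambda})$ as $\lambda\to\infty$, uniformly near $(x_0,\xi_0)$ and for some $\delta>0$, then $(x_0,\xi_0)\notin\WF_A(\nu)$. The set $\WF_A(\nu)$ is conic, and $\nu$ is real-analytic near any point over which it is empty.

\begin{prop}\label{prop:local}
Consider a chain of length $d$ avoiding $S$, with target $U$ and span $L$. Let $\pi$ be the orthogonal projection to $L^\perp$. If $x\in S\cap U$ is isolated in $S\cap(x+L)$, then $x\notin T$. Moreover, $\pi$ maps every neighborhood of $x$ in $S$ onto a neighborhood of $\pi x$.
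\end{prop}
\begin{proof}
Assume $x=0$, and write points as $(y,t)\in L^\perp\times L$. There are arbitrarily small open balls $D'\subset L^\perp$ and $D''\subset L$, centered at $0$, such that $D=D'\times D''\subset U$ and $S\cap\overline D\subset L^\perp\times\frac14D''$. Fix $\eps_0>0$ such that the chain avoids $S_{\eps_0}$ and $S_{\eps_0}\cap\overline D\subset L^\perp\times\frac13D''$. For a distribution $v$ supported in $S_{\eps_0}$, let $\pi_*v$ be the push-forward of $v|_D$ to $D'$.

\smallskip
\textbf{First part: analytic push-forwards.} We claim that there are $s,C_3>0$ with the following property. Let $\lambda_0\ge1$, and let $\nu$ be supported in $S_{\eps_0}$ and $(\lambda,M)$-admissible for all $\lambda\ge\lambda_0$. Then on $\{|y|<2s\}\subset D'$ the measure $\pi_*\nu$ is given by a function that is holomorphic and bounded by $Me^{C_3\lambda_0}$ on the complex ball of radius $2s$.

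Let $M=1$ and $\lambda\ge\lambda_0$. Let $y\in\frac12D'$, and let $\xi\in L^\perp$ with $\big||\xi|-R_0\big|\le1$. Denote by $\Phi^D_\rho$ the transform of $\nu|_D$. If $t\in\frac12D''$, then $\Phi^D_\rho((y,t),\xi)$ differs from $\Phi_\rho((y,t),\xi)$ by a Gaussian tail. So it is exponentially small in $\lambda$, by Proposition \ref{prop:chain}(b). If $t\notin\frac12D''$, it is bounded by $\exp(-\lambda\dist(t,\frac13D'')^2/2\rho)$.

The integral of $\Phi_\rho^D$ over $t\in L$ is $(2\pi\rho/\lambda)^{d/2}$ times the transform $\Phi^f_\rho(y,\xi)$ of the measure $f=\pi_*\nu$ on $L^\perp$. Hence $\Phi^f_\rho(y,\xi)=O(e^{-\delta\lambda})$, where $\delta>0$ and the implied constant are independent of $\nu$ and $\lambda_0$. For $\lambda\le\lambda_0$ we use $|\Phi_\rho^f|\le1$. Thus
\[
\|f\|_*:=|f|(D')+\sup_{\lambda\geq1,\,y,\,\xi}e^{\delta\lambda}|\Phi^f_\rho(y,\xi)|=O(e^{\delta\lambda_0}).
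\]
The measures on $D'$ with $\|f\|_*<\infty$ form a Banach space, and each of them is real-analytic near $0$. Let $F_j$ consist of those that are given on $|y|<1/j$ by a function holomorphic and bounded by $j$ on the complex ball of radius $1/j$. The sets $F_j$ are convex, symmetric, and closed by Montel's theorem, and they cover the space. By Baire's theorem one of them is a neighborhood of $0$. This proves the claim.

\smallskip
\textbf{Second part: moments of $u$.} Let $\BB$ be the complex ball $|y|<s$. For $\varphi\in\cP$ put $f_\varphi=\pi_*(\varphi u)$. We claim that $f_\varphi$ extends holomorphically to $\BB$, and that
\begin{equation}\label{eq:growth}
\limsup_{j\to\infty}\ \sup_\BB|f_{q^j\varphi}|^{1/j}\le e^{C_4N}\|q\|_S\quad\text{for all }q\in\cP_N,
\end{equation}
where $C_4=4\pi C_3$.

By homogeneity it suffices to bound the left side by $e^{C_4N}$ when $\|q\|_S<1$. Choose $\eps\le\eps_0$ with $|q|\le1$ on $S_\eps$. Cutting off a fundamental solution of a high power of the Laplacian, we write the Dirac mass as $\Delta^l\chi_1+\chi_2$. Here the $\chi_i$ are supported in $B(0,\eps)$ and so smooth that $\mu_i=u*\chi_i$ is continuous. Then
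\[
u=\Delta^l\mu_1+\mu_2,\qquad\supp\mu_i\subset S_\eps,\qquad W(\mu_i)\subset W(u).
\]
By the Leibniz rule, $q^j\varphi u$ is a combination of a bounded number of terms $\partial^\alpha(q^{j'}\varphi'\mu_i)$, with coefficients polynomially bounded in $j$. Here $|\alpha|\le2l$, $0\le j'\le j$, and $\varphi'$ runs over a finite subset of $\cP$ independent of $j$. The map $\pi_*$ commutes with derivatives in $y$ and kills derivatives in $t$. So the claim follows from Lemma \ref{lem:powers}, the first part, and Cauchy's estimates.

\smallskip
\textbf{Third part: finite rank.} By Lemma \ref{lem:powers} with $j=0$ and Proposition \ref{prop:chain}(b), the wave front sets of $\mu_1$ and $\mu_2$ contain no covector of $L^\perp$ over $U$. The same then holds for $u$. Therefore $u|_D$ is a smooth family of distributions $u_y$ on $D''$, indexed by $y\in D'$; see \cite[Theorem 8.2.12]{Hor}. We have $\{y\}\times\supp u_y\subset S$, and $f_\varphi(y)=u_y(\varphi(y,\cdot))$ for real $y\in\BB$.

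Consider the $\cP$-module $\cM_y=\{\varphi(y,\cdot)u_y\mid\varphi\in\cP\}$. As $D$ has diameter less than $1$, the algebra $\cP$ is dense in $C^\infty(D)$. So $\dim\cM_y$ is the rank of the bilinear form $(\varphi,\psi)\mapsto f_{\varphi\psi}(y)$. This dimension is finite exactly when $\supp u_y$ is finite. In that case $\cM_y$ is a direct sum of nonzero submodules, one supported at each $t\in\supp u_y$, on which $q-q(y,t)$ is nilpotent. Hence
\begin{equation}\label{eq:trace}
\tr(q\,|\,\cM_y)=\sum_{t\in\supp u_y}n_t\,q(y,t)\quad\text{for all }q\in\cP,
\end{equation}
with integers $n_t\ge1$ independent of $q$.

Since $\cH^c(S\cap U)<\infty$, Eilenberg's inequality \cite[Theorem 7.7]{Mattila} shows that almost every fiber of $\pi$ meets $S\cap U$ in a finite set. So $\dim\cM_y$ is bounded on a set of real $y\in\BB$ of positive measure. By analyticity, all sufficiently large minors $\det(f_{\varphi_i\psi_k})$ vanish identically on $\BB$. Choose
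\[
G=(f_{\varphi_i\psi_k})_{i,k=1}^m\quad\text{with}\quad g=\det G\not\equiv0
\]
and $m$ maximal. Here $m\ge1$ because $0\in S$. Call $y\in\BB$ \emph{generic} if it is real and $g(y)\ne0$. For generic $y$, the elements $\varphi_iu_y$ form a basis of $\cM_y$, and the coordinates of $qu_y$ are
\begin{equation}\label{eq:coord}
(a_1,\dots,a_m)=(f_{q\psi_1},\dots,f_{q\psi_m})\,G^{-1}.
\end{equation}
In particular $u_y\neq0$ for generic $y$. As $\pi(S\cap D)$ is closed in $D'$, this proves the last assertion of the proposition.

\smallskip
\textbf{Fourth part: traces.} For generic $y$, multiplication by $q\in\cP_N$ on $\cM_y$ has the matrix $H_q=(f_{q\varphi_i\psi_k})\,G^{-1}$. The identity $H_{q^j}=H_q^j$ extends by analyticity to $\BB\setminus\{g=0\}$. By \eqref{eq:growth}, the spectral radius of $H_q$ is at most $e^{C_4N}\|q\|_S$ there. By Riemann's extension theorem, $\tau_q=\tr H_q$ is holomorphic on $\BB$, and
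\begin{equation}\label{eq:tau}
\sup_\BB|\tau_q|\le m\,e^{C_4N}\|q\|_S .
\end{equation}

For generic $y$, the element $q-\sum_ia_i\varphi_i$ annihilates $\cM_y$, so $\tau_{|q|^2}=\sum_ia_i\tau_{\varphi_i\bar q}$. By \eqref{eq:coord}, the function $g\,\tau_{|q|^2}$ therefore lies in the ideal generated by $f_{q\psi_1},\dots,f_{q\psi_m}$ in the ring of holomorphic functions on $\BB$.

Let $J\geq1$ be an integer. Require the $m$ functions $f_{q\psi_k}$ to vanish at $0$ to order at least $J+\operatorname{ord}_0g$. This imposes $O(J^c)$ linear conditions on $q\in\cP_N$, and it forces $\tau_{|q|^2}$ to vanish to order at least $J$. Let $y$ be generic with $|y|<s/2$, and let $t\in\supp u_y$. By \eqref{eq:trace}, \eqref{eq:tau} and the Schwarz lemma,
\[
|q(y,t)|^2\le\tau_{|q|^2}(y)\le2^{-J}m\,e^{2C_4N}\|q\|_S^2 .
\]
Such points $(y,t)$ are dense in $S\cap D\cap\{|y|<s/2\}$, since almost every real $y\in\BB$ is generic. Taking $J$ to be a large multiple of $N$ shows that $D\cap\{|y|<s/2\}$ is tame.
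\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:null}]
By Proposition \ref{prop:ae}, it suffices to show that $T\cap U=\emptyset$ for the target $U$ of any chain of length $d$ avoiding $S$. Almost every fiber of $\pi$ meets $S\cap U$ in a finite set. So $\pi(T\cap U)$ is a null set in $L^\perp$, by Proposition \ref{prop:local}.

Suppose that $x\in T\cap U$. Then Lemma \ref{lem:ball} applies to $E=T$ in a ball $B(x,r)\subset U$. Together with Remark \ref{rem:shrink}, it gives a chain of length $d+1$ that avoids $T$ and has a target meeting $T$. This contradicts Lemma \ref{lem:tamechain}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

By Theorems \ref{thm:remove} and \ref{thm:null}, the set $T$ is empty, so $[0,1]^n$ is tame. By periodicity, $\cP_N$ has a subspace of codimension $O(N^c)$ on which $\|q\|_S\le e^{-N}\|q\|_S$. Its elements vanish on $S$. Hence
\[
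\dim\big(\cP_N|_S\big)=O(N^c).
\]
Let $V$ be the Zariski closure of $S$. If $\dim V>c$, then some $c+1$ coordinates are algebraically independent on $V$. Their monomials would give at least a constant times $N^{c+1}$ independent elements of $\cP_N|_S$. So $\dim V\le c$.

The real algebraic set $X=V\cap\T^n$ has dimension at most $c$, because $V$ contains the local complexification of any analytic submanifold of $X$. Stratify $X$ into finitely many connected semialgebraic analytic manifolds \cite[Section 9.1]{BCR}. The strata of dimension $c$ are open in $X$.

Let $Y$ be such a stratum and let $x\in S\cap Y$. Take all $x_i=x$, an orthonormal basis $\omega_1,\dots,\omega_d$ of the normal space of $Y$ at $x$, and small, rapidly decreasing radii. Remark \ref{rem:shrink} gives a chain to which Proposition \ref{prop:local} applies at $x$. Near $x$, the projection $\pi$ is a chart of $Y$, and $S\subset Y$. So $S$ contains a neighborhood of $x$ in $Y$. Thus $S\cap Y$ is open and closed in $Y$.

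The remaining strata are $\cH^c$-null. By Theorem \ref{thm:size}, $S$ is therefore the closure of a nonempty union of $c$-dimensional strata. It is semialgebraic of pure dimension $c$, and $\dim V=c$. \qed

\section{Proof of Theorem \ref{thm:LY}}\label{sec:LY}

The hypothesis of (1) holds in all three cases. A closed half of a great circle is connected and lies in no open hemisphere, so $W(u)$ is $1$-narrow. By Theorem \ref{thm:main}, some Laurent polynomial $P\ne0$ vanishes on $S$. Choose $P$ with the fewest irreducible factors.

\smallskip
\textbf{Claim:} the zero set of each irreducible factor $p$ of $P$ is invariant under $z\mapsto1/\bar z$.

Otherwise $\Sigma(p)$ lies in the intersection of two distinct irreducible hypersurfaces, and so has dimension at most $n-2$. Since $S$ has pure dimension $n-1$, the polynomial $P/p$ would vanish on $S$. This proves the claim.

\smallskip
A connected component of a compact set is the intersection of the relatively open and closed subsets containing it. Hence $W(u)\cap\Sph$, which is nonempty, splits into disjoint compact sets $Z_1,\dots,Z_r$, each in an open hemisphere. Assign every $k\in\Z^n\setminus\{0\}$ to a set $Z_j$ nearest to $k/|k|$, and assign $0$ to $Z_1$. This splits the Fourier series as $u=\sum_ju_j$ with $W(u_j)\subset\R_{\ge0}Z_j$.

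The series of $u_j$ converges to a holomorphic function $F_j$ on $\R^n+iK_j$, where
\[
K_j=\{y\mid\langle y,\xi\rangle>0\text{ for all }\xi\in Z_j\}\ne\emptyset,
\]
and $u_j$ is the boundary value of $F_j$. The analytic wave front set of a tempered distribution only contains directions in the limit cone at infinity of its Fourier support \cite[Lemma 8.4.17]{Hor}. Up to an entire function, $u_j$ has Fourier support in any given conic neighborhood of $Z_j$. So
\begin{equation}\label{eq:WF}
\WF_A(u_j)\subset\R^n\times\R_{>0}Z_j .
\end{equation}

Since $u$ has finite order, $P^lu=0$ for some $l$. Then $Q_j=P^lu_j=-\sum_{i\ne j}P^lu_i$ has spectral cone $\{0\}$, so it is entire. Comparing Fourier coefficients gives $P^lF_j=Q_j$. Thus $F_j$ extends to a meromorphic function $Q_j/P^l$ on $(\C^*)^n$, and $\sum_jF_j=0$.

Irreducible algebraic hypersurfaces are irreducible as analytic sets. So the polar set $Y_j$ of $F_j$ is a union of hypersurfaces $\{p=0\}$, with $p$ an irreducible factor of $P$. These hypersurfaces miss the tube over $K_j$, and by the claim also the tube over $-K_j$. Each such $p$ is therefore essentially Lee--Yang with respect to $K_j$.

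We now show that $S$ is the torus part of $\bigcup_jY_j$. Near a real point outside this union we have $u_j=F_j$ for all $j$, so $u=0$ there. Conversely, let $x\notin S$. Then $\sum_ju_j=0$ near $x$. The sets $Z_j$ are disjoint, so \eqref{eq:WF} shows that each $u_j$ is analytic near $x$. As $P^lu_j=Q_j$, the function $F_j$ has no pole at $x$. This proves (1).

For (2), take as the $Z_j$ the nonempty ones among $W(u)\cap\Sph\cap\pm C$. Each $K_j$ contains $\mathrm{int}(C^*)$ or its negative. So the product of the factors found above is essentially Lee--Yang with respect to $\mathrm{int}(C^*)$.

For (3), let $v$ be the part of the Fourier series of $u$ with $k\in C$. The Fourier support of $P^lv=-P^l(u-v)$ lies within bounded distance of both $C$ and $-C$, so it is finite. \qed

\medskip
The following observation is needed in the next remark and in Section \ref{sec:sharp}.

\begin{lem}\label{lem:tangent}
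Let $p$ be essentially Lee--Yang with respect to $K$, and let $\gamma$ be a real-analytic map with values in $\Sigma(p)$. Then no vector of $K$ lies in the image of $D\gamma$.
\end{lem}
\begin{proof}
If $D\gamma(s)v\in K$, then $\operatorname{Im}\gamma(s+i\eps v)=\eps D\gamma(s)v+O(\eps^2)$ lies in $K$ for small $\eps>0$. But $p(\exp(2\pi i\gamma))$ also vanishes at complex points near $s$.
\end{proof}

\begin{rem}
Theorem \ref{thm:LY} recovers the theorem of \cite{AK}, with $C^1$ in place of $C^{1+\eps}$. It gives $\supp m_\ell=\Sigma(p)$ with $p$ square-free, and we check as in \cite{AK} that $\supp m_\ell=\Sigma$. Consider the open subset of the parameter manifold where $\ell$ is not tangent. A dense part of it is mapped to smooth points of $\{p=0\}$, so by Lemma \ref{lem:tangent} its normals lie in $C\cup-C$. Hence $|\langle\mathbf n,\ell\rangle|$ is bounded below on it, and it is also closed. The image of any other component would contain a line in direction $\ell$. This is impossible, as such a line is dense modulo $\Z^n$.

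If $\Sigma$ is a manifold, then $\nabla p\ne0$ on it. Indeed, a multiple zero along a line in direction $\ell$ would split into distinct real zeros on generic nearby lines, whereas $\Sigma$ is locally a graph in that direction.
\end{rem}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\textbf{Parts (1) and (2).} Let $\mu_\eps$ be the image of Lebesgue measure on $\R/\Z$ under $t\mapsto(t,\eps\sin2\pi t)\in(\R/\Z)^2$. Its support is Zariski dense, because $\exp(\pi\eps(z-1/z))$ is a transcendental function of $z$.

For (1), a change of coordinates in $\mathrm{GL}_n(\Z)$ makes the subspace $\R^{d+1}\times\{0\}$. Take the product of $\mu_\eps$, a point mass in $(\R/\Z)^{d-1}$, and the Haar measure of $(\R/\Z)^{c-1}$.

For (2), we may similarly assume that the second coordinate vector is interior to $C$. Let $\mu$ be the product of $\mu_\eps$ with the Haar measure of $(\R/\Z)^{n-2}$. Its frequencies have the form $k=(k_1,k_2,0,\dots,0)$. Outside $C\cup-C$ they satisfy $|k_1|\ge\theta|k|$ for some $\theta>0$. Shifting the contour by $\pm ih$ gives
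\[
|\widehat\mu(k)|\le\exp\big(-2\pi h|k_1|+2\pi\eps|k_2|\sinh2\pi h\big).
\]
Choose $h$ large and then $\eps$ small.

\medskip
\textbf{Part (3).} We use an inner function, as in Meyer's construction \cite{Meyer}. Let $I(z)=\exp\frac{z+1}{z-1}$, and let $\mu$ be the image of the Haar measure of $\T$ under $z\mapsto(z,1/I(z))$. Then $\widehat\mu(k)$ is the mean of $z^{-k_1}I(z)^{k_2}$. It vanishes for $k_1<0<k_2$, and by conjugation for $k_2<0<k_1$. So $\mu$ is a lighthouse for the positive quadrant. Its support is the union of the transcendental curve $z_2I(z_1)=1$ and the circle $z_1=1$. For $n>2$, take the product with a Haar measure.

\medskip
\textbf{Part (4).} It suffices to treat $n=3$ and to show that every vector is tangent to the surface somewhere. The product with $(\R/\Z)^{n-3}$ then has the same property and a $1$-narrow spectral cone. Our use of sign changes is modeled on \cite{AKKV}. Consider the vectors
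\begin{gather*}
v_1=(1,\eps,-1),\qquad v_2=(1,0,1),\qquad v_3=(1,1,1),\\
v_4=(1,1,-1),\qquad v_5=(0,1,-1),\qquad v_6=(0,1,1).
\end{gather*}
Call $k\in\R^3$ \emph{good} if, after possibly replacing $k$ by $-k$, there is $i\in\{1,\dots,6\}$ such that $\langle k,v_j\rangle<0$ for $j<i$ and $\langle k,v_j\rangle>0$ for $j>i$. This condition is open in $(k,\eps)$.

\smallskip
\textbf{Claim:} for small $\eps$, every plane through $0$ contains a good vector.

By compactness of the set of planes, it suffices to treat $\eps=0$. The plane contains some $k=(k_1,k_2,0)\ne0$, for which
\[
(\langle k,v_j\rangle)_j=(k_1,\,k_1,\,k_1+k_2,\,k_1+k_2,\,k_2,\,k_2).
\]
If no entry vanishes, then $k$ is good. This covers in particular the plane $k_3=0$. Otherwise the sign pattern of $k$ or $-k$ is one of
\[
(0,0,+,+,+,+),\qquad(-,-,0,0,+,+),\qquad(-,-,-,-,0,0).
\]
Add a small multiple of a vector of the plane with nonzero third coordinate. For one sign of the multiple, the two vanishing entries become strictly increasing, and the new vector is good. This proves the claim.

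\smallskip
Fix a small rational $\eps>0$. A direct computation gives
\begin{equation}\label{eq:cross}
v_1\times v_2+v_3\times v_4+v_5\times v_6+\eps\,v_2\times v_3=0,
\end{equation}
and these four cross products span $\R^3$. So $0$ is interior to their convex hull. Multiply all $v_j$ by a positive integer so that they lie in $\Z^3$.

Choose $\theta_1,\dots,\theta_6$ such that no three of the circles $s_1+js_2=\theta_j$ in $(\R/\Z)^2$ have a common point. For $0<r<1$ put $a_j=re^{2\pi i\theta_j}$, and define real-analytic functions $g_j\colon\R\to\R$ by
\[
e^{2\pi ig_j(\theta)}=b_j(e^{2\pi i\theta}),\qquad b_j(z)=z\,\frac{z-a_j}{1-\bar a_jz}.
\]
Then $g_j'(\theta)=1+(1-r^2)|e^{2\pi i\theta}-a_j|^{-2}>0$. Let $\mu$ be the image of Haar measure under
\[
\gamma\colon(\R/\Z)^2\to(\R/\Z)^3,\qquad\gamma(s)=\sum_{j=1}^6g_j(s_1+js_2)\,v_j .
\]

Let $k$ be good. After a change of sign, there is $\tau\in\frac12+\Z$ such that the numbers $(j-\tau)\langle k,v_j\rangle$ are nonnegative and not all zero. If $k\in\Z^3$, then $\widehat\mu(-k)$ is the mean of
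\[
\prod_jb_j\big(e^{2\pi i(s_1+js_2)}\big)^{\langle k,v_j\rangle}.
\]
Since $b_j(0)=0$, all frequencies of each nonconstant factor have positive inner product with $(-\tau,1)$. So the mean is zero. Hence $W(\mu)$ contains no good vector, and by the claim it contains no plane. As $\mu$ is real, $W(\mu)$ is $1$-narrow.

For good $k\in\R^3$ we also have
\[
\langle k,\partial_2\gamma-\tau\partial_1\gamma\rangle=\sum_j(j-\tau)\,g_j'\,\langle k,v_j\rangle>0 .
\]
By the claim, the orthogonal complement of the image of $D\gamma$ contains no plane. So $\gamma$ is an immersion. Its normal is
\[
\partial_1\gamma\times\partial_2\gamma=\sum_{i<j}(j-i)\,g_i'g_j'\;v_i\times v_j .
\]
Consider a common point of the $i$th and $j$th circles, $i<j$, and let $r\to1$. There $g_i'$ and $g_j'$ tend to infinity, while the other four derivatives stay bounded. So the direction of the normal tends to that of $v_i\times v_j$.

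By \eqref{eq:cross}, for $r$ close to $1$ the origin lies in the convex hull of the normals. Since $(\R/\Z)^2$ is connected, every $\ell\in\R^3$ is tangent to $\gamma$ somewhere. If the image of $\gamma$ lay in a finite union of sets $\Sigma(p)$, then by analyticity it would lie in one of them. By Lemma \ref{lem:tangent}, that $p$ is not essentially Lee--Yang. \qed

\section{Appendix}

\subsection*{Proof of Lemma \ref{lem:gauss}}
Since $\nu$ has variation at most $1$ per period and $\lambda/\rho\ge1$, we have
\begin{equation}\label{eq:mass}
\int e^{-\lambda|y-x|^2/4\rho}\,d|\nu|(y)=O(1).
\end{equation}
Here and below, implied constants depend only on $n$.

\begin{proof}[Proof of (1)]
Expanding $\nu$ in its Fourier series gives
\[
\Phi_1(x,\xi)=(2\pi/\lambda)^{n/2}\sum_{k\in\Z^n}\widehat\nu(k)\,e^{2\pi i\langle k,x\rangle}e^{-|2\pi k-\lambda\xi|^2/2\lambda}.
\]
We have $|\widehat\nu|\le1$, and for each $k$ either $|\widehat\nu(k)|\le e^{-\lambda}$ or $|2\pi k-\lambda\xi|\ge\lambda$. In both cases the $k$th term is at most $e^{-\lambda/4}e^{-|2\pi k-\lambda\xi|^2/4\lambda}$ in modulus. The sum of these Gaussians is $O(\lambda^{n/2})$.
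\end{proof}

\begin{proof}[Proof of (2)]
Let $\zeta$ be a centered Gaussian vector with independent coordinates of variance $\sigma^2=(1/\rho'-1/\rho)/\lambda\le1/\rho'\lambda$. Then $\Phi_{\rho'}(x,\xi)$ is the expectation of $\Phi_\rho(x,\xi+\zeta)$. The event $|\zeta|>1$ has probability at most $2^{n/2}e^{-\rho'\lambda/4}$, and $\Phi_\rho=O(1)$ by \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of (3)]
Put $\tau=\rho\lambda$, $w=\sqrt\delta\le\frac14$ and $b=we^{-\pi R/w}\le w/2$, so that $\delta'=b^2/2$. Fix $x\in B(x_0,\delta'\rho)$ and write $v=(y-x)/\rho$. The entire function
\[
f(z)=\int\exp\Big(\tau\big(-\tfrac12|v|^2+z\langle v,\omega\rangle-i\langle\xi,v\rangle\big)\Big)\,d\nu(y)
\]
satisfies, for real $a$ and $t$,
\begin{equation}\label{eq:f}
|f(a-it)|=e^{\tau a^2/2}\,|\Phi_\rho(x+a\rho\omega,\xi+t\omega)| .
\end{equation}

We claim that $f(a-it)=O(e^{\tau\delta'})$ in the strip $-b\le a\le w-b$. For $a\le0$ this follows from \eqref{eq:mass} and \eqref{eq:f}. Let $0\le a\le\frac14$. The ball $B(x_0+\rho\omega,\rho)$ contributes at most $e^{\tau a^2/2-\lambda}\le1$. Outside this ball, $v_0=(y-x_0)/\rho$ satisfies $2\langle v_0,\omega\rangle\le|v_0|^2$. Since $|v-v_0|<\delta'$, this gives $\langle v,\omega\rangle\le|v|^2+2\delta'$. So the integrand is at most $e^{\tau\delta'}e^{-\tau|v|^2/4}$ in modulus, and \eqref{eq:mass} proves the claim.

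For $C_0$ large, the subharmonic function $\psi=\tau^{-1}\log(|f|/C_0A)$ is thus at most $\delta'$ in the strip. On the segment $t=0$, the hypothesis and \eqref{eq:f} give $\psi\le a^2/2-\delta\le-\delta/2$. The Phragm\'en--Lindel\"of principle in the two half-strips yields
\[
\psi(a-it)\le\delta'-\frac\delta2\,\sin\frac{\pi(a+b)}w\;e^{-\pi|t|/w}.
\]
Take $a=0$ and $|t|\le R$, and use $\sin(\pi b/w)\ge2b/w$. The right side is then at most $\delta'-b^2=-\delta'$. By \eqref{eq:f}, this is the required bound.
\end{proof}

\end{document}
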